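\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\kl}{kl}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\title{The limit profile of the cyclic adjacent transposition shuffle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that after $\frac{n^3}{2\pi^2}(\log n+2c)$ steps, the total variation distance of the cyclic adjacent transposition (CAT) shuffle from uniformity tends to $\erf(e^{-c}/\sqrt8)$, whatever the directions of the sweeps. We also find the limit profiles of the random adjacent transposition shuffle and of the associated exclusion processes. In particular, two conjectures of Nam and Nestoridi hold.
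\end{abstract}

\section{Introduction}
When a deck of cards mixes abruptly, what happens during the transition? A cutoff theorem gives the leading term of the mixing time. The \emph{limit profile} gives the length of the transition and the distance to uniformity throughout it. We determine the limit profile of the cyclic adjacent transposition shuffle, by showing that for a large class of time-inhomogeneous shuffles the distance of the whole deck can be read off from the laws of the individual cards.

Lay $n$ cards on the sites $[n]=\{1,\dots,n\}$. A \emph{schedule} is a sequence $e_1,e_2,\dots$ of elements of $[n-1]$. At step $t$, a fair coin decides whether the cards at the sites $e_t$ and $e_t+1$ are exchanged. The coins are independent of each other and of the schedule. A \emph{CAT shuffle} has a schedule made of sweeps, each equal to $1,2,\dots,n-1$ or to $n-1,\dots,2,1$. We allow any deterministic or random sequence of directions. Independent uniform directions give the model of Nam and Nestoridi \cite{NN}, and a constant direction gives their \emph{single-directional} model. If instead the $e_t$ are independent and uniform, we get the random adjacent transposition (AT) shuffle.

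Let $\sigma_t(b)$ be the position of card $b$ at time $t$. By symmetry we may take $\sigma_0=\id$. Writing $\nu_t$ for the law of $\sigma_t$ and $\mu$ for the uniform measure on the symmetric group $\mathfrak S_n$, set
\[
d(t):=\|\nu_t-\mu\|_{T.V.}=\frac12\sum_{\sigma}|\nu_t(\sigma)-\mu(\sigma)|,
\qquad t_{mix}(\varepsilon):=\min\{t: d(t)\le\varepsilon\}.
\]
Our main result is the following. Here $\erf(x)=\frac2{\sqrt\pi}\int_0^xe^{-y^2}dy$.

\begin{theorem}\label{main}
Consider a CAT shuffle with $v:=1$, or the AT shuffle with $v:=2$.
\begin{enumerate}
\item[\textnormal{(a)}] For every $c\in\mathbb R$,
\[
\lim_{n\to\infty}d\left(\left\lfloor\frac{vn^3}{2\pi^2}(\log n+2c)\right\rfloor\right)=\erf\left(\frac{e^{-c}}{\sqrt8}\right).
\]
\item[\textnormal{(b)}] For every $\varepsilon\in(0,1)$,
\[
t_{mix}(\varepsilon)=\frac{vn^3}{2\pi^2}\log n-\frac{vn^3}{\pi^2}\log\left(\sqrt8\,\erf^{-1}(\varepsilon)\right)+o(n^3).
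\]
\end{enumerate}
\end{theorem}

Behind Theorem \ref{main} is a principle that requires very little of the schedule. Call a deterministic schedule \emph{$R$-balanced} if it can be cut into consecutive \emph{rounds}, each containing every element of $[n-1]$ at least once and at most $R$ times. The rounds need not be related to each other. Define the one-card distance
\[
\chi_t:=\Bigg(\sum_{b,x\in[n]}\Big(\PP(\sigma_t(b)=x)-\frac1n\Big)^2\Bigg)^{1/2}.
\]

\begin{theorem}\label{general}
For each $n$, take any $R$-balanced schedule, where $R=n^{o(1)}$.
\begin{enumerate}
\item[\textnormal{(a)}] As $n\to\infty$, we have $\;\sup_{t\ge0}\big|d(t)-\erf\big(\chi_t\sqrt{n/8}\big)\big|\to0$.
\item[\textnormal{(b)}] If $R$ is bounded, then for every $\varepsilon\in(0,1)$ the time $t_{mix}(\varepsilon)$ is of order $n^3\log n$, and $t_{mix}(\varepsilon)-t_{mix}(1-\varepsilon)=O(n^3)$.
\end{enumerate}
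\end{theorem}

Thus every systematic scan of the path exhibits cutoff, even if the order of the edges is changed arbitrarily from one scan to the next.

For the CAT shuffle with independent uniform directions, Nam and Nestoridi \cite{NN} located the cutoff at $\frac{n^3}{2\pi^2}\log n$, with an error $O(n^3\log\log n)$ in the lower bound and $o(n^3\log n)$ in the upper bound. They conjectured that the single-directional shuffle has cutoff at the same time, which Theorem \ref{main} confirms. They also conjectured that the systematic exclusion process with $k\le n/2$ particles has cutoff at $\frac{n^3}{2\pi^2}\log k$ whenever $k\to\infty$. Theorem \ref{exclusion} below proves this and gives the profile.

For the AT shuffle, Wilson \cite{Wilson} obtained the sharp lower bound and Lacoin \cite{Lacoin} proved cutoff. Tang and Yang \cite{TY} recently extended Lacoin's theorem to inhomogeneous conductances. These results concern the leading term. To our knowledge, the order of the window was not known for either the AT or the CAT shuffle.

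Finer results are available on the cycle. Lacoin \cite{LacoinProfile} found a Gaussian profile for the exclusion process by comparing its law with an exponential tilt of the uniform measure; see Chen \cite{Chen} for tori. Defant \cite{Defant} proved cutoff for the AT shuffle on the cycle, with a window that in our time scale is $O(n^3\log\log n)$. Jiang \cite{Jiang} obtained a Gaussian profile for the Rudvalis shuffle, which amounts to a fixed sweep around the cycle. That proof uses the octopus inequality and representation theory to bound the $\chi^2$-distance, and then shows that one statistic exhausts the bound.

\subsection{Proof outline}
We bound the relative entropy of the deck with the exact constant. This forces $\nu_t$ to be close to an exponential tilt of $\mu$, in the spirit of \cite{LacoinProfile,Jiang}.

To bound the entropy, we reveal the trajectories of the cards in a random order, and compare the conditional law of a card that is still hidden with its unconditional law. This reduction was used by Defant \cite{Defant}. Conditioning on trajectories and splitting the entropy card by card appear earlier in work of Morris \cite{Morris06,Morris09}. Our main task is to make the comparison with a \emph{relative} error that is a negative power of $n$, without any spectral information. Two facts make this possible.
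\begin{enumerate}
\item[(i)] Both laws are given by products of matrices that average two adjacent coordinates. The size of such a product, measured by its height function, is supermultiplicative.
\item[(ii)] The fluctuations of the conditional law form a martingale, whose size is proportional to the current distance of that law from uniformity.
\end{enumerate}
By (i) and (ii), noise created at an intermediate time is, at the final time, smaller than the one-card distance by a factor of about $\sqrt m$, where $m$ is the number of hidden cards.

\subsection{Organization of the paper}
The entropy criterion is proved in \S\ref{seccrit}. We study one and two cards in \S\ref{secone}, and the hidden cards in \S\ref{sechidden}. Theorems \ref{main} and \ref{general} are deduced in \S\ref{secprofile}, and \S\ref{secex} treats the exclusion process. The only computation specific to the CAT and AT schedules is in the Appendix. Throughout, $n$ is large and $C$ is an absolute constant that may change from line to line.

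\section{An entropy criterion}\label{seccrit}
Let $H(\nu|\mu)=\sum_\sigma\nu(\sigma)\log(\nu(\sigma)/\mu(\sigma))$. We use two known facts about a uniform permutation $\sigma$. First, if a real $n\times n$ matrix $w\ne0$ has zero row and column sums, then $W(\sigma)=\sum_bw(b,\sigma(b))$ has mean zero and variance $s^2=\frac1{n-1}\sum w(b,x)^2$, and the Kolmogorov distance between $W/s$ and a standard Gaussian is at most $C\sum|w(b,x)|^3/(ns^3)$ (Bolthausen \cite{Bolthausen}). Second, for $f_1,\dots,f_n\ge0$,
\begin{equation}\label{CLL}
\E\prod_{b}f_b(\sigma(b))\le\prod_b\Big(\frac1n\sum_xf_b(x)^2\Big)^{1/2}
\end{equation}
(Carlen, Lieb and Loss \cite{CLL}).

\begin{lemma}\label{criterion}
For each $n$, let $\nu$ be a probability measure on $\mathfrak S_n$, let $w$ be a matrix with zero row and column sums, and let $W(\sigma)=\sum_bw(b,\sigma(b))$. Suppose that for some $a\in[0,\infty)$,
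\begin{enumerate}
\item[\textnormal{(a)}] $\max|w|\to0$ and $\frac1n\sum_{b,x}w(b,x)^2\to a^2$;
\item[\textnormal{(b)}] $\nu(W)\to a^2$;
\item[\textnormal{(c)}] $\limsup H(\nu|\mu)\le a^2/2$.
\end{enumerate}
Then $\|\frac{d\nu}{d\mu}-e^{W-a^2/2}\|_{L^1(\mu)}\to0$ and $\frac12\|e^{W-a^2/2}-1\|_{L^1(\mu)}\to\erf(a/\sqrt8)$. In particular, $\|\nu-\mu\|_{T.V.}\to\erf(a/\sqrt8)$.
\end{lemma}

\begin{proof}
Under $\mu$, the variable $W$ converges in law to $aZ$, with $Z$ a standard Gaussian. This follows from Bolthausen's bound if $a>0$ and from the variance formula if $a=0$. By \eqref{CLL} and the inequality $e^y\le1+y+y^2$ for $|y|\le1$, we have $\mu(e^{2W})\le\exp(\frac8n\sum w^2)$. So $e^W$ is uniformly integrable, which gives
\[
\mu(e^W)\to e^{a^2/2},\qquad
\tfrac12\mu\big(|e^{W-a^2/2}-1|\big)\to\tfrac12\E|e^{aZ-a^2/2}-1|=\erf(a/\sqrt8).
\]
For the tilted measure $\widetilde\mu:=e^W\mu/\mu(e^W)$, we get
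\[
0\le H(\nu|\widetilde\mu)=H(\nu|\mu)-\nu(W)+\log\mu(e^W)\le o(1).
\]
Pinsker's inequality yields $\|\nu-\widetilde\mu\|_{T.V.}\to0$.
\end{proof}

\section{Following one or two cards}\label{secone}
From here until the end of \S\ref{subsecgeneral}, the schedule is deterministic and $R$-balanced, with $R=n^{o(1)}$.

We borrow a notation from \cite{EKY}. For a nonnegative, possibly random $X$ and a deterministic $y$, write $X\prec y$ if for all $\varepsilon,A>0$ we have $\PP(X>n^\varepsilon y)\le n^{-A}$ for large $n$, uniformly in all other parameters. Such bounds can be multiplied, summed or maximized over polynomially many indices, and conditioned on events of probability at least $1/n$. If $X\le n^Cy$, then $X\prec y$ if and only if each fixed moment of $X/y$ is at most $n^{o(1)}$. Hence, by Burkholder's inequalities, a martingale $(X_s)_{s\le t}$ with $t\le n^C$ and $|X_s|\le n^Cy$ satisfies
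\begin{equation}\label{burk}
|X_t-X_0|\prec y\quad\Longleftrightarrow\quad\sum_{s\le t}(X_s-X_{s-1})^2\prec y^2 .
\end{equation}

\subsection{Averaging products}
For $e\in[m-1]$, let $A_e$ be the symmetric $m\times m$ matrix that replaces the coordinates $e$ and $e+1$ of a vector by their average. The \emph{averaging product} with \emph{word} $j_1\dots j_r$ is $Q=A_{j_1}\cdots A_{j_r}$. It is doubly stochastic, and $Q^\top$ is the product with the reversed word. Put $\bar Q(i,j)=Q(i,j)-1/m$ and define the height function
\[
h_Q(i,j):=\sum_{i'\le i,\;j'\le j}\bar Q(i',j'),\qquad 0\le i,j\le m,
\]
which is the mean of the height function used in \cite{Wilson,Lacoin,NN}. We measure $Q$ in three ways:
\[
\Delta(Q):=m\max_{i,j}|\bar Q(i,j)|,\qquad
\beta(Q):=\max_{i,j}\Big|\sum_{j'\le j}\bar Q(i,j')\Big|,\qquad
\theta(Q):=\frac1m\max_{i,j}|h_Q(i,j)|.
\]
Both $\Delta$ and $\theta$ are invariant under transposition.

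The \emph{dual walk} of $Q$ lives on $\{0,\dots,m\}$. It reads the word of $Q$ from right to left, and takes a fair $\pm1$ step whenever the current letter equals its position. It is therefore absorbed at $0$ and $m$. Let $Y^j$ be its final position when it starts at $j$. Multiplying a product $P$ on the right by $A_e$ replaces $h_P(i,e)$ by the average of $h_P(i,e-1)$ and $h_P(i,e+1)$, and changes no other height. Thus
\begin{equation}\label{dual}
h_{PQ}(i,j)=\E\,h_P(i,Y^j),\qquad\qquad \sum_{j'\le j}Q(i,j')=\PP(Y^j\ge i).
\end{equation}
The second identity follows from the first with $P=I$, since $h_I(i,j)=i\wedge j-ij/m$ and $\E Y^j=j$.

The \emph{variation} of a finite sequence is the sum of the absolute differences of its consecutive terms.

\begin{lemma}\label{shape}
Let $P$ and $Q$ be $m\times m$ averaging products.
\begin{enumerate}
\item[\textnormal{(a)}] Every row and column of $Q$ has variation at most $4\Delta(Q)/m$.
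\item[\textnormal{(b)}] $\Delta(PQ)\le4\Delta(P)\beta(Q^\top)$ and $\beta(PQ)\le4\Delta(P)\theta(Q)$.
\item[\textnormal{(c)}] $\theta(P)\theta(Q)\le\theta(PQ)\le\theta(P)\wedge\theta(Q)$.
\item[\textnormal{(d)}] If the word of $Q$ has $N\ge1$ disjoint intervals that each contain every letter of $[m-1]$, then $\Delta(Q)\le m\min\{N^{-1/2},2^{-\lfloor N/m^2\rfloor}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Averaging two adjacent terms of a unimodal sequence leaves it unimodal. So the rows and columns of $Q$ are unimodal, and the variation of each is at most twice its range.

(b) We have $\overline{PQ}=\bar P\bar Q$, and the columns of $\bar Q$ sum to zero. Sum by parts in the middle index and apply (a) to the rows of $P$.

(c) The upper bound follows from \eqref{dual} and transposition. For the lower bound, note that $h_P(i,\cdot)$ is concave, because its increments are nonincreasing when $P=I$ and averaging preserves this. It also vanishes at $0$ and $m$. If $i_0$ is a row in which $h_P$ attains its maximum, then for all $i,j$,
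\[
h_P(i_0,j)\ge\theta(P)\,\big(j\wedge(m-j)\big)\ge\theta(P)\,h_I(i,j).
\]
By \eqref{dual}, it follows that $h_{PQ}(i_0,j)\ge\theta(P)h_Q(i,j)$.

(d) Run the dual walks from $j-1$ and $j$ with the same coin for each letter. Their difference is a time change of a simple random walk started at $1$ and absorbed at $0$ and $m$. Until it is absorbed, at least one dual walk is in $[m-1]$, so the difference moves during each of the $N$ intervals. By \eqref{dual},
\[
\bar Q(i,j)=\E\Big[\one_{\{Y^{j-1}<i\le Y^j\}}-\frac{Y^j-Y^{j-1}}m\Big].
\]
The integrand lies in $[-1,1]$ and vanishes if the difference has been absorbed. The probability of surviving $N$ steps is at most $\binom N{\lfloor N/2\rfloor}2^{-N}\le N^{-1/2}$. It is also at most $2^{-\lfloor N/m^2\rfloor}$, since the mean absorption time from any site is at most $m^2/4$.
\end{proof}

\subsection{The one-card matrix}
A single card moves between times $s$ and $t$ according to the $n\times n$ averaging product
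\[
M_{s,t}:=A_{e_{s+1}}\cdots A_{e_t}.
\]
Put $g_t:=n\bar M_{0,t}$, so that $\chi_t^2=n^{-2}\sum_{b,x}g_t(b,x)^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{easy}
\theta(M_{0,t})\le\chi_t\le\Delta(M_{0,t}).
\end{equation}

\begin{lemma}\label{speed}
From any starting point, the dual walk takes on average at most $25R^2$ steps while reading a round or a part of one. Consequently, with $\tau:=\lfloor n^2/(100R)^2\rfloor$, we have $\theta(M_{s,t})\ge1/10$ whenever $(s,t]$ is contained in $4\tau$ consecutive rounds.
\end{lemma}

\begin{proof}
Let $T$ be the number of steps and $D$ the maximal displacement. The walk leaves each site at most $R$ times, so $T\le R(2D+1)$. Doob's inequality gives $\E D\le2\sqrt{\E T}$. Hence $\E T\le R(4\sqrt{\E T}+1)$, and $\E T\le25R^2$.

For the second claim take $y=\lfloor n/2\rfloor$. Then $\E|Y^y-y|\le\sqrt{100R^2\tau}\le n/10$. Since $h_I(y,\cdot)$ is $1$-Lipschitz and $h_I(y,y)\ge n/5$, the claim follows from \eqref{dual}.
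\end{proof}

If $\theta(M_{0,t})<1/10$, then $(0,t]$ contains at least $4\tau$ rounds. We then cut it into \emph{stages} at times $0=t_0<\dots<t_l=t$, where $l\ge4$. Each stage consists of $\tau$ rounds, except that the last one also takes the remainder and lies within $2\tau$ rounds. Write $\theta_{p,q}:=\theta(M_{t_p,t_q})$. By Lemmas \ref{shape}(c) and \ref{speed},
\begin{equation}\label{mult}
\theta_{p,p}\ge\tfrac1{10},\qquad
\theta_{p,q}\,\theta_{q,r}\le\theta_{p,r}\quad(p\le q\le r),\qquad
\theta_{p+1,q}\vee\theta_{p,q-1}\le10\,\theta_{p,q}\quad(p<q).
\end{equation}
Call $t$ \emph{admissible} if $n^{-2/3}\le\chi_t<1/10$.

\begin{lemma}\label{stages}
If $\theta(M_{0,t})<1/10$, then $\beta(M_{t_p,t_q})\prec\theta_{p,q}$ for all $p\le q$, and $\Delta(M_{0,t})\prec\theta(M_{0,t})$. If $t$ is admissible, then moreover $\theta_{p,q}\ge1/n$, $\,l\prec1$ and $t\le n^4$.
\end{lemma}

\begin{proof}
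By Lemma \ref{shape}(d), each stage satisfies $\Delta(M_{t_p,t_{p+1}})\le n/\sqrt\tau\prec1$. For $p<q$, Lemma \ref{shape}(b) gives $\beta(M_{t_p,t_q})\prec\theta_{p+1,q}\le10\theta_{p,q}$. For $p=q$ we use $\beta\le1$. Both inequalities of Lemma \ref{shape}(b) together give
\[
\Delta(M_{0,t})\le16\,\Delta(M_{0,t_1})\,\theta_{1,l-1}\,\Delta(M_{t_{l-1},t})\prec\theta_{0,l}.
\]
If $t$ is admissible, this and \eqref{easy} yield $\theta_{p,q}\ge\theta_{0,l}\ge1/n$. Finally, $n^{-2/3}\le n2^{-\lfloor l\tau/n^2\rfloor}$ by Lemma \ref{shape}(d), so $l\tau\le Cn^2\log n$. The bounds on $l$ and $t$ follow.
\end{proof}

\subsection{Meeting estimates}
Two cards \emph{meet} at step $s$ if they occupy the sites $e_s$ and $e_s+1$ at time $s-1$.

\begin{lemma}\label{meet}
\begin{enumerate}
\item[\textnormal{(a)}] The probability that two distinct cards $b,b'$ do not meet by time $t$ is at most $\frac1n\sum_x|g_t(b,x)-g_t(b',x)|$.
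\item[\textnormal{(b)}] There is an absolute constant $c_0>0$ such that two cards at distance at most $\ell\in\mathbb N$ at the start of a round meet within $\ell^2$ rounds with probability at least $c_0R^{-4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the reflection argument of Karlin and McGregor \cite{KM}. Let $b<b'$, and let $X,X'$ be independent with laws $M_{0,t}(b,\cdot)$ and $M_{0,t}(b',\cdot)$. We claim that
\begin{equation}\label{sign}
\PP(b,b'\text{ do not meet by time }t)=\E\,\mathrm{sgn}(\sigma_t(b')-\sigma_t(b))=\E\,\mathrm{sgn}(X'-X).
\end{equation}
Cards that do not meet keep their order, and reversing the coin at the first meeting exchanges their final positions. This gives the first equality. Next, for an antisymmetric function $F$ on $[n]^2$ and a transposition $\pi$,
\[
\tfrac12\big(F(x,y)+F(\pi x,\pi y)\big)=\tfrac14\big(F(x,y)+F(\pi x,y)+F(x,\pi y)+F(\pi x,\pi y)\big).
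\]
Indeed, this is clear if $\pi$ fixes $x$ or $y$, and otherwise both sides vanish. The result is again antisymmetric, so induction gives the second equality. Part (a) follows, since the right side of \eqref{sign} would vanish if $X'$ had the law of $X$.

For (b), shift time so that the cards start at $b<b'\le b+\ell$, and let $t$ be the end of round $\ell^2$. By \eqref{dual},
\[
\PP(X\le x)-\PP(X'\le x)=\PP(Y^x\in J),\qquad J:=\{b,\dots,b'-1\}\subset[n-1].
\]
Write $Y^x=B_T$, where $B$ is a simple random walk on $\mathbb Z$ and $T$ is the number of steps taken. Then $\E T\le25R^2\ell^2$, and $T\ge\ell^2$ unless $Y^x\in\{0,n\}$. With probability bounded below, $B_{\ell^2}$ is at distance at least $\ell/2$ from $J$. By the reflection principle, for every $A\ge1$ the walk $B$ therefore avoids $J$ during $[\ell^2,A\ell^2]$ with probability at least $c_1A^{-1/2}$, where $c_1\in(0,1)$ is absolute. Taking $A=(50R^2/c_1)^2$, we get
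\[
\PP(Y^x\notin J)\ge\frac{c_1}{\sqrt A}-\frac{25R^2}A=\frac{c_1^2}{100R^2}=:\delta .
\]
Let $x$ be the least site with $\PP(X\le x)\ge1-\delta/2$. Then $\PP(X\ge x)\ge\delta/2$ and $\PP(X'\le x)\ge\delta/2$. By \eqref{sign}, the meeting probability is at least $\PP(X'\le X)\ge\delta^2/4$.
\end{proof}

\section{Following the hidden cards}\label{sechidden}
Fix an admissible time $t$. Let $S$ be a uniform $m$-element subset of $[n]$, independent of the coins. We call its elements the \emph{hidden} cards. Each set $S_s:=\sigma_s(S)$ is uniform, so Hoeffding's inequality for sampling without replacement gives, for deterministic $f$,
\begin{equation}\label{sample}
\Big|\frac1m\sum_{x\in S_s}f(x)-\frac1n\sum_{x\in[n]}f(x)\Big|\prec m^{-1/2}\|f\|_\infty .
\end{equation}
Let $\G$ be generated by $S$ and by the trajectories up to time $t$ of all cards outside $S$. Define
\[
G(b,x):=m\,\PP(\sigma_t(b)=x\mid\G)-1,\qquad b\in S,\ x\in S_t .
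\]
This section shows that $G$ is close to $g_t$.

\begin{proposition}\label{key}
Uniformly over admissible $t$ and $n^{1/3}\le m\le n$,
\[
\textnormal{(a)}\quad\max_{b\in S,\,x\in S_t}|G(b,x)|\prec\chi_t;\qquad\quad
\textnormal{(b)}\quad\frac1{m^2}\sum_{b\in S,\,x\in S_t}|G(b,x)-g_t(b,x)|\prec m^{-1/6}\chi_t .
\]
\end{proposition}

\subsection{The conditional shuffle}
List $S_s$ as $r_s(1)<\dots<r_s(m)$. The card at $r_s(j)$ has \emph{rank} $j$. Call step $s$ \emph{hidden} if two hidden cards meet at that step, and give it the letter $j$ if their ranks are $j$ and $j+1$. Other steps do not change any rank. Let $Q_{s,s'}$ be the $m\times m$ averaging product whose word lists the letters of the hidden steps in $(s,s']$.

Given $S$, prescribing the trajectories of the other cards determines which steps are hidden. It fixes the coins of all other steps and puts no constraint on the coins of the hidden ones. Given $\G$, these coins are therefore independent and fair, so
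\begin{equation}\label{GQ}
G(r_0(i),r_t(j))=m\,\bar Q_{0,t}(i,j).
\end{equation}
Reversing the coin at the first meeting of two distinct hidden cards $b,b'$ affects no other card. Hence
\begin{equation}\label{rows}
\frac1m\sum_{x\in S_t}|G(b,x)-G(b',x)|\le2\,\PP(b,b'\text{ do not meet by time }t\mid\G).
\end{equation}
The columns of $G$ sum to zero. Averaging \eqref{rows} over $b'$ and using Lemma \ref{meet}(a), we obtain a bound that is valid for every $m$ and every $b\in S$:
\begin{equation}\label{few}
\E\Big[\frac1m\sum_{x\in S_t}|G(b,x)|\;\Big|\;S\Big]\le4\Delta(M_{0,t})\prec\chi_t .
\end{equation}

\begin{lemma}\label{smooth}
If $m\ge n^{1/3}$, then $\Delta(Q_{t_p,t_{p+1}})\prec1$ for every stage.
\end{lemma}

\begin{proof}
Let $\ell=\lceil(n/m)\log^2n\rceil$. The set $S_s$ misses a given interval of $\ell$ sites with probability at most $e^{-\log^2n}$. So, outside an event of probability $n^Ce^{-\log^2n}$, hidden cards of consecutive ranks are within distance $\ell$ at all times $s\le t$.

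Consider a group of $\ell^2$ rounds, at whose start the cards of ranks $j$ and $j+1$ are within distance $\ell$. Until the letter $j$ occurs, the first of these cards has rank at most $j$ and the second has rank at least $j+1$. So the letter $j$ occurs if they meet. By Lemma \ref{meet}(b), this has probability at least $c_0R^{-4}$ given the past.

It follows that, outside an event of probability $n^Ce^{-\log^2n}$, every letter occurs in each run of $\lceil c_0^{-1}R^4\log^2n\rceil$ consecutive groups. A stage contains $m^2n^{-o(1)}$ disjoint runs, and Lemma \ref{shape}(d) concludes the proof.
\end{proof}

\subsection{The martingale estimate}
Fix $q\le l$, $i\in[m]$ and $x\in[n]$. For $s\le t_q$ define two functions on $[n]$ by
\[
z_s(r_s(j)):=\sum_{i'\le i}\bar Q_{0,s}(i',j),\quad z_s:=0\ \text{ off }S_s,\qquad\qquad
f_s(y):=\sum_{x'\le x}\bar M_{s,t_q}(y,x').
\]
Set
\[
X_s=X_s^{q,i,x}:=\frac1m\sum_{y\in[n]}z_s(y)f_s(y),\qquad U_s:=\beta(Q_{0,s}^\top).
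\]
Then $\|z_s\|_\infty\le U_s\le1$. Since averaging does not increase the supremum norm, $U_s$ is nonincreasing and $\|f_s\|_\infty$ is nondecreasing in $s$. As $z_s$ has sum zero,
\begin{equation}\label{end}
X_{t_q}=\frac1m\,h_{Q_{0,t_q}}\big(i,\,|S_{t_q}\cap[x]|\big).
\end{equation}

\begin{lemma}\label{mart}
Let $\Lambda\ge1$ be deterministic, and suppose that $U_{t_p}\prec\Lambda\theta_{0,p}$ for all $p\le l$. Then, for all $q,i,x$,
\[
|X_{t_q}-X_0|\prec\Lambda\,m^{-1/2}\,\theta_{0,q}.
\]
\end{lemma}

\begin{proof}
We work in the filtration generated by $S$ and all the coins. Write $e=e_s$. Since $f_{s-1}=A_ef_s$, the process $F^b_s:=f_s(\sigma_s(b))$ is a martingale for each card $b$. Its increment has absolute value $\frac12|f_s(e)-f_s(e+1)|$ when $b$ is at $e$ or $e+1$. Also,
\[
X_s-X_{s-1}=\frac1m\sum_y(z_s-A_ez_{s-1})(y)\,f_s(y).
\]
If neither or both of the cards at $e,e+1$ are hidden, then $z_s=A_ez_{s-1}$ and this increment vanishes. If exactly one of them, say $b$, is hidden, then the coin decides whether the values of $z_{s-1}$ at $e$ and $e+1$ are exchanged. In that case
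\[
X_s-X_{s-1}=\pm\frac1{2m}\big(z_{s-1}(e)-z_{s-1}(e+1)\big)\big(f_s(e)-f_s(e+1)\big)
\]
with a fair sign. One of the two values of $z_{s-1}$ is zero, so $|X_s-X_{s-1}|\le\frac1mU_{s-1}|F^b_s-F^b_{s-1}|$. Thus $X$ is a martingale, and
\begin{equation}\label{QV}
\sum_{s\le t_q}(X_s-X_{s-1})^2\le\frac1{m^2}\sum_{p<q}U_{t_p}^2\sum_{b\in S}\ \sum_{t_p<s\le t_{p+1}}(F^b_s-F^b_{s-1})^2 .
\end{equation}
For $s\le t_{p+1}$, Lemma \ref{stages} and \eqref{mult} give $|F_s^b|\le\beta(M_{t_{p+1},t_q})\prec\theta_{p,q}$. By \eqref{burk}, the innermost sum in \eqref{QV} is $\prec\theta_{p,q}^2$, simultaneously for all $b\in[n]$. Since $\theta_{0,p}\theta_{p,q}\le\theta_{0,q}$ and $l\prec1$, the right side of \eqref{QV} is $\prec\Lambda^2\theta_{0,q}^2/m$. A second application of \eqref{burk} proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
\emph{Part (a).} Suppose that the hypothesis of Lemma \ref{mart} holds with some $\Lambda$. We have $|X_0|\le\beta(M_{0,t_q})\prec\theta_{0,q}$. Maximizing \eqref{end} over $i$ and $x$ therefore gives
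\[
\theta(Q_{0,t_q})\prec(1+\Lambda n^{-1/6})\,\theta_{0,q}.
\]
By Lemma \ref{shape}(b), Lemma \ref{smooth} and \eqref{mult}, for $q<l$,
\[
U_{t_{q+1}}\le4\,\Delta(Q_{t_q,t_{q+1}})\,\theta(Q_{0,t_q})\prec(1+\Lambda n^{-1/6})\,\theta_{0,q+1}.
\]
Also $U_0\le10\theta_{0,0}$. So the hypothesis holds with $1+\Lambda n^{-1/6}$ in place of $\Lambda$. It holds with $\Lambda=n$ by Lemma \ref{stages}, and six iterations bring $\Lambda$ down to a constant:
\begin{equation}\label{boot}
\beta(Q_{0,t_p}^\top)\prec\theta_{0,p}\qquad\text{for all }p\le l.
\end{equation}
The set $S_{t_1}$ is uniform and independent of the later coins. The same argument, run on the stages from $t_1$ to $t_l$, therefore gives $\beta(Q_{t_1,t}^\top)\prec\theta_{1,l}\le10\chi_t$. By \eqref{GQ} and Lemmas \ref{shape}(b) and \ref{smooth},
\[
\max|G|=\Delta(Q_{0,t})\le4\,\Delta(Q_{0,t_1})\,\beta(Q_{t_1,t}^\top)\prec\chi_t .
\]

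\emph{Part (b).} Take $q=l$ and let $S'=\{r_0(1),\dots,r_0(i)\}$. Then $f_0(b)=\frac1n\sum_{y\le x}g_t(b,y)$, and
\[
X_t=\frac1{m^2}\sum_{b\in S'}\ \sum_{y\in S_t\cap[x]}G(b,y),\qquad
X_0=\frac1m\sum_{b\in S'}f_0(b)-\frac i{m^2}\sum_{b\in S}f_0(b).
\]
By \eqref{boot} and Lemma \ref{mart}, $|X_t-X_0|\prec m^{-1/2}\chi_t$. Recall that $\max|g_t|\prec\chi_t$. Apply \eqref{sample} at time $0$ to $f_0$, whose sum is zero, and at time $t$ to the $n$ functions $g_t(b,\cdot)\one_{[x]}$. For the $m\times m$ array $D:=G-g_t$ on $S\times S_t$, this gives
\[
\Gamma:=\max_{i,x}\frac1{m^2}\Big|\sum_{b\in S'}\ \sum_{y\in S_t\cap[x]}D(b,y)\Big|\prec m^{-1/2}\chi_t .
\]
By Lemma \ref{shape}(a), the rows and columns of $D$ have variation at most $V:=4\Delta(Q_{0,t})+4\Delta(M_{0,t})$, and $V\prec\chi_t$.

Split each of $S$ and $S_t$ into $L=\lceil m^{1/6}\rceil$ groups of at most $2m/L$ consecutive elements. Average $D$ over these groups, first in one variable and then in the other. Each averaging moves $D$ by at most $2m^2V/L$ in $\ell^1$. The result is constant on each of $L^2$ rectangles, and its sum over each rectangle is at most $4m^2\Gamma$ in absolute value. Therefore
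\[
\frac1{m^2}\sum|D|\le\frac{4V}L+4L^2\Gamma\prec m^{-1/6}\chi_t ,
\]
as claimed. \qed

\section{The limit profile}\label{secprofile}
\subsection{The entropy estimate}
Let $\psi(z):=(1+z)\log(1+z)-z$. For $-1\le z\le n-1$ we have the elementary bounds
\begin{equation}\label{psi}
0\le\psi(z)\le\min\big\{z^2,\ \tfrac12z^2+|z|^3,\ |z|\log n\big\}.
\end{equation}

\begin{proposition}\label{entropy}
If $t=t(n)$ satisfies $\sqrt n\,\chi_t\to a\in(0,\infty)$, then $\limsup H(\nu_t|\mu)\le a^2/2$.
\end{proposition}

\begin{proof}
Such a time is admissible. Reveal the positions $\sigma_t(b)$ in an independent uniform order of the cards. By the chain rule, $H(\nu_t|\mu)$ is a sum over the number $m$ of unrevealed cards. The $m$-th term is the expected relative entropy of the conditional law of the next position, with respect to the uniform law on the $m$ vacant sites. The unrevealed cards form a uniform set $S$, and the next card is uniform in $S$. By convexity, the term can only increase if we condition on the whole trajectories of the revealed cards. Hence
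\[
H(\nu_t|\mu)\le\sum_{m=1}^nH_m,\qquad H_m:=\E\,\frac1{m^2}\sum_{b\in S,\,x\in S_t}\psi(G(b,x)).
\]
By \eqref{few} and \eqref{psi}, the terms with $m<n^{1/3}$ add up to at most $n^{1/3+o(1)}\chi_t=o(1)$.

Let $m\ge n^{1/3}$. Given the coins, the event $\{b\in S,\,x\in S_t\}$ has probability $m/n$ if $\sigma_t(b)=x$, and at most $(m/n)^2$ otherwise. So
\[
\E\,\frac1{m^2}\sum_{b\in S,\,x\in S_t}g_t(b,x)^2\le\chi_t^2+\frac{\Delta(M_{0,t})^2}m .
\]
Moreover, $\psi(G)\le\frac12g_t^2+\frac12|G-g_t|\,|G+g_t|+|G|^3$. Proposition \ref{key} now gives
\[
H_m\le\tfrac12\chi_t^2+n^{o(1)}\big(n^{-1/18}\chi_t^2+\chi_t^3\big)=\frac{a^2+o(1)}{2n}
\]
uniformly in $m$, and the result follows by summation.
\end{proof}

\subsection{Proof of Theorem \ref{general}}\label{subsecgeneral}
For (a), it suffices to show that $d(t)\to\erf(a/\sqrt8)$ along any subsequence and any times $t=t(n)$ with $\sqrt n\chi_t\to a\in[0,\infty]$. If $0<a<\infty$, we apply Lemma \ref{criterion} with $w=g_t$. Indeed, $\max|g_t|\prec n^{-1/2}$, we have $\nu_t(W)=\frac1n\sum g_t^2=n\chi_t^2$, and Proposition \ref{entropy} gives the entropy bound.

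For the other two cases, fix $a'\in(0,\infty)$ and let $s$ be the first time with $\sqrt n\chi_s\le a'$. By Lemmas \ref{shape}(c) and \ref{speed}, $\theta(M_{0,s-1})\le10\theta(M_{0,s})\le10a'/\sqrt n$. So $\Delta(M_{0,s-1})\prec n^{-1/2}$ by Lemma \ref{stages}, and
\[
n(\chi_{s-1}^2-\chi_s^2)=\frac n2\sum_b\big(M_{0,s-1}(b,e_s)-M_{0,s-1}(b,e_s+1)\big)^2\le2\Delta(M_{0,s-1})^2\to0 .
\]
Thus $\sqrt n\chi_s\to a'$ and $d(s)\to\erf(a'/\sqrt8)$. Both $d$ and $\chi$ are nonincreasing in time. Letting $a'\to0$ settles the case $a=0$, and letting $a'\to\infty$ settles the case $a=\infty$.

For (b), note that $\chi_t$ is the Hilbert--Schmidt norm of $\bar M_{0,t}=\bar M_{0,s}\bar M_{s,t}$, so that $\chi_t\le\chi_s\Delta(M_{s,t})$. By Lemma \ref{shape}(d), $\chi$ is at least halved in any $4n^2$ rounds. On the other hand, Lemmas \ref{shape}(c) and \ref{speed} give $\chi_t\ge10^{-j}$ during the first $4j\tau$ rounds. When $R$ is bounded, a round has length of order $n$ and $\tau$ is of order $n^2$. Since $\chi_0\le\sqrt n$, part (b) follows from part (a). \qed

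\subsection{Proof of Theorem \ref{main}}
It remains to identify $g_t$ for the CAT and AT schedules. Let $\|f\|^2=\frac1n\sum_xf(x)^2$ and put
\[
\varphi_j(x):=\sqrt2\cos\frac{\pi j(x-1/2)}n,\qquad
\kappa_u(b,x):=\sum_{j=1}^{n-1}e^{-\pi^2j^2u}\varphi_j(b)\varphi_j(x).
\]
The functions $1,\varphi_1,\dots,\varphi_{n-1}$ form an orthonormal basis. Write $\varphi=\varphi_1$, $u=t/(vn^3)$ and $\lambda=e^{-\pi^2u}$. For $u\ge1$,
\begin{equation}\label{kappa}
|\kappa_u(b,x)-\lambda\varphi(b)\varphi(x)|\le C\lambda^4,\qquad
|\kappa_u(b,x)-\kappa_u(b',x)|\le C\lambda\frac{|b-b'|}n .
\end{equation}
We say that a schedule is \emph{regular} at time $t$ if it agrees up to time $t$ with a $\lceil3\log^2n\rceil$-balanced schedule, and
\begin{equation}\label{regular}
\max_b\|g_t(b,\cdot)-\kappa_u(b,\cdot)\|\le n^{-1/20}\lambda .
\end{equation}
The following lemma is proved in the Appendix.

\begin{lemma}\label{onecard}
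Let $t=t(n)$ satisfy $2\le u\le\log n$. For large $n$, every CAT schedule is regular at time $t$. The AT schedule is regular at time $t$ with probability $1-o(1)$.
\end{lemma}

Let $t$ be the time in Theorem \ref{main}(a), so that $\sqrt n\lambda\to a:=e^{-c}$. First fix a regular schedule for each $n$. By \eqref{kappa} and \eqref{regular}, $\chi_t=(1+o(1))\lambda$. Take $w(b,x)=\lambda\varphi(b)\varphi(x)$. Then $\max|w|\to0$, and both $\frac1n\sum w^2$ and $\nu_t(W)=\frac1n\sum wg_t$ tend to $a^2$. Proposition \ref{entropy} and Lemma \ref{criterion} give
\[
\Big\|\frac{d\nu_t}{d\mu}-e^{W-a^2/2}\Big\|_{L^1(\mu)}\to0 .
\]
The regular schedules were arbitrary, so this convergence is uniform over them. Since $W$ does not depend on the schedule, Lemma \ref{onecard} shows that the convergence persists after averaging over a random schedule. This proves (a). Part (b) follows because $d$ is nonincreasing and the profile is continuous and strictly decreasing. \qed

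\section{Application to exclusion processes}\label{secex}
Declare the cards of a $k$-element set $\xi$ to be identical particles. Then $\sigma_t(\xi)$ is the systematic simple exclusion process of \cite{NN} for a CAT schedule, and the usual simple exclusion process on the segment for the AT schedule. Let $d_k(t)$ be its total variation distance from the uniform law on $k$-element sets, maximized over $\xi$. Exchanging particles and holes, we may assume that $k\le n/2$.

\begin{theorem}\label{exclusion}
In the setting of Theorem \ref{main}, suppose that $k\to\infty$, $k\le n/2$ and $k/n\to\alpha$. Then, for every $c\in\mathbb R$,
\[
\lim_{n\to\infty}d_k\left(\left\lfloor\frac{vn^3}{2\pi^2}(\log k+2c)\right\rfloor\right)
=\erf\left(\frac{e^{-c}}{2\sqrt{1-\alpha}}\cdot\frac{\sin\pi\alpha}{\pi\alpha}\right),
\]
where the last fraction is $1$ if $\alpha=0$.
\end{theorem}

By passing to subsequences, we get cutoff at $\frac{vn^3}{2\pi^2}\log k$ with window $n^3$ even if $k/n$ does not converge.

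Let $t$ be the time in the theorem, and fix a regular schedule. Now $\sqrt k\lambda\to e^{-c}$ and $\chi_t=(1+o(1))\lambda$, so $t$ is admissible. As $k$ may grow slowly, we need a version of Proposition \ref{key}(b) for each single card.

\begin{lemma}\label{eachcard}
Uniformly over $b\in[n]$ and $n^{1/3}\le m\le n$,
\[
\E\Big[\frac1m\sum_{x\in S_t}\big(G(b,x)-\lambda\varphi(b)\varphi(x)\big)^2\;\Big|\;b\in S\Big]=o(\lambda^2).
\]
\end{lemma}

\begin{proof}
For $b'\in S$ let $\delta(b')=\frac1m\sum_{x\in S_t}|G(b',x)-\kappa_u(b',x)|$. Combining Proposition \ref{key}(b), \eqref{regular}, and \eqref{sample} for the functions $|g_t(b',\cdot)-\kappa_u(b',\cdot)|$, we get
\[
\frac1m\sum_{b'\in S}\delta(b')\prec n^{-1/20}\lambda .
\]
Condition on $b\in S$, and let $J=\{b'\in S:|b'-b|\le n^{39/40}\}$. By \eqref{sample}, $m/|J|\prec n^{1/40}$. By \eqref{rows} and \eqref{kappa},
\[
\delta(b)\le\frac1{|J|}\sum_{b'\in J}\delta(b')+\frac2{|J|}\sum_{b'\in J\setminus\{b\}}\PP(b,b'\text{ do not meet by time }t\mid\G)+Cn^{-1/40}\lambda .
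\]
The first term is $\prec n^{-1/40}\lambda$. Given $S$, the second has mean at most $Cn^{-1/40}\lambda$, by Lemma \ref{meet}(a), \eqref{kappa} and \eqref{regular}. Thus $\E[\delta(b)\mid b\in S]\prec n^{-1/40}\lambda$. Proposition \ref{key}(a) gives $\max|G-\kappa_u|\prec\lambda$, so the lemma holds with $\kappa_u(b,x)$ in place of $\lambda\varphi(b)\varphi(x)$. These two differ by $O(\lambda^4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exclusion}]
Fix $\xi$, and put $\rho=k/n$ and $\bar\varphi=\frac1k\sum_{b\in\xi}\varphi(b)$. Let $\nu$ be the law of a permutation $\sigma$ chosen uniformly subject to $\sigma(\xi)=\sigma_t(\xi)$. Its relative entropy and total variation distance from $\mu$ are those of the exclusion process from its equilibrium. We claim that
\begin{equation}\label{exent}
H(\nu|\mu)\le\frac{k\lambda^2\bar\varphi^2}{2(1-\rho)}+o(1).
\end{equation}

This time, reveal the occupation of the \emph{sites} in an independent uniform order. When $m$ sites remain, the cards on them form a uniform set $S$ independent of the coins, and the next site is uniform in $S_t$. Put
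\[
\hat\rho=\frac{|S\cap\xi|}m,\qquad\omega(x)=\frac1m\sum_{b\in S\cap\xi}G(b,x).
\]
Given $\G$, a site $x\in S_t$ is occupied with probability $\hat\rho+\omega(x)$. The corresponding conditional probability in equilibrium is $\hat\rho$. The chain rule and convexity give
\begin{equation}\label{exchain}
H(\nu|\mu)\le\sum_{m=1}^n\E\,\frac1m\sum_{x\in S_t}\kl(x),\qquad
\kl(x):=\hat\rho\,\psi\Big(\frac{\omega(x)}{\hat\rho}\Big)+(1-\hat\rho)\,\psi\Big(\frac{-\omega(x)}{1-\hat\rho}\Big),
\end{equation}
with $\kl(x)=0$ if $\hat\rho\in\{0,1\}$. Both arguments of $\psi$ are averages of entries of $G$, so $\kl(x)\le2|\omega(x)|\log n\le2\log n$ by \eqref{psi}. By \eqref{few}, the terms with $m<n^{1/3}$ add up to at most $n^{1/3+o(1)}\rho\lambda=o(1)$.

Let $m\ge n^{1/3}$. By \eqref{sample}, we may discard an event of probability at most $n^{-10}$ and assume that
\[
|\hat\rho-\rho|\le n^{-1/7},\qquad\Big|\frac1m\sum_{x\in S_t}\varphi(x)^2-1\Big|\le n^{-1/7}.
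\]
For each $\varepsilon>0$ there are $\delta_\varepsilon,C_\varepsilon>0$ such that
\begin{equation}\label{psi2}
\psi(y+z)\le\tfrac{1+\varepsilon}2y^2+C_\varepsilon z^2\qquad\text{whenever }|y|\le\delta_\varepsilon\text{ and }y+z\ge-1.
\end{equation}
This follows from Taylor's formula if $|z|\le\delta_\varepsilon$, and from $\psi(y+z)\le(y+z)^2\le4z^2$ otherwise. When $\hat\rho>0$, let $\hat\varphi$ be the average of $\varphi$ over $S\cap\xi$, and write $\omega(x)/\hat\rho=\lambda\hat\varphi\varphi(x)+z(x)$. Apply \eqref{psi2} to both terms of $\kl(x)$, and Jensen's inequality to $z(x)^2$. This yields
\begin{equation}\label{klbound}
(1-\hat\rho)\kl(x)\le\frac{1+\varepsilon}2\,\lambda^2\hat\rho\,\hat\varphi^2\varphi(x)^2
+\frac{C_\varepsilon}m\sum_{b\in S\cap\xi}\big(G(b,x)-\lambda\varphi(b)\varphi(x)\big)^2 .
\end{equation}
By Lemma \ref{eachcard}, the last term contributes $o(\rho\lambda^2)$ to \eqref{exchain} for each $m$, and so $o(k\lambda^2)=o(1)$ in total. Given $|S\cap\xi|=i\ge1$, the variable $\hat\varphi$ has mean $\bar\varphi$ and variance at most $2/i$. Also $\PP(S\cap\xi\ne\emptyset)\le1\wedge m\rho$. Therefore
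\[
\sum_{m=1}^n\E[\hat\rho\,\hat\varphi^2]\le\sum_{m=1}^n\Big(\rho\bar\varphi^2+2\big(\rho\wedge\tfrac1m\big)\Big)\le k\bar\varphi^2+4+2\log k .
\]
Since $\lambda^2\log k\to0$ and $\varepsilon$ is arbitrary, \eqref{exent} follows from \eqref{exchain} and \eqref{klbound}.

Now pass to a subsequence along which $k\lambda^2\bar\varphi^2/(1-\rho)\to a^2$, and take
\[
w(b,x)=\frac{\lambda\bar\varphi}{1-\rho}\big(\one_\xi(b)-\rho\big)\varphi(x),
\qquad\text{so that}\qquad
W(\sigma)=\frac{\lambda\bar\varphi}{1-\rho}\sum_{x\in\sigma(\xi)}\varphi(x).
\]
Then $\max|w|\to0$ and $\frac1n\sum w^2\to a^2$. By \eqref{regular}, $\E\varphi(\sigma_t(b))=\lambda\varphi(b)+o(\lambda)$ uniformly in $b$, so $\nu(W)\to a^2$. By Lemma \ref{criterion}, the distance to equilibrium tends to $\erf(a/\sqrt8)$. As in the proof of Theorem \ref{main}, this extends to random schedules because $W$ does not depend on the schedule. Finally, $|\bar\varphi|$ is largest for $\xi=[k]$, where
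\[
\bar\varphi=\frac{\sqrt2\,\sin(\pi k/n)}{2k\sin(\pi/2n)}\longrightarrow\sqrt2\,\frac{\sin\pi\alpha}{\pi\alpha}.\qedhere
\]
\end{proof}

\section{Appendix}
\subsection{The one-card estimate: proof of Lemma \ref{onecard}}
For a CAT schedule, the rounds are the sweeps. For the AT schedule, take rounds of $\lceil n\log^2n\rceil$ steps. By Chernoff's bound, except with probability smaller than any power of $n$, each of the first $n^3$ rounds contains every edge between $1$ and $3\log^2n$ times. It remains to prove \eqref{regular}.

Cut $(0,t]$ into $r\le\log n$ segments, each starting at the start of a round, of lengths $vn^3u_i$ with $1\le u_i\le3$. Let $M_i$ be the one-card matrix of the $i$-th segment, and set
\[
\epsilon_{i,j}:=M_i\varphi_j-e^{-\pi^2j^2u_i}\varphi_j .
\]
We show in \S\ref{subsecCAT} and \S\ref{subsecAT} that
\begin{equation}\label{low}
\|\epsilon_{i,j}\|_\infty\le n^{-1/8}\qquad\text{for all }i\le r\text{ and }j\le n^{1/8},
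\end{equation}
always for a CAT schedule and with probability $1-o(1)$ for the AT schedule.

For the higher modes, Lemma \ref{shape}(d) gives $\Delta(M_i)\le C\log n$. The partial sums of $\varphi_j$ are at most $n/j$ in absolute value, so summation by parts and Lemma \ref{shape}(a) give $\|\epsilon_{i,j}\|_\infty\le Cj^{-1}\log n$.

Put $K_u=\kappa_u/n$, and for a matrix $B$ let $\|B\|_*=\max_b\|nB(b,\cdot)\|$. By Parseval's identity,
\[
\|\bar M_i-K_{u_i}\|_*=\max_b\Big(\sum_{j=1}^{n-1}\epsilon_{i,j}(b)^2\Big)^{1/2}\le Cn^{-1/16}\log n=:\eta .
\]
The operator norm satisfies $\|B\|_{op}\le\|B\|_*$ and $\|BB'\|_*\le\|B\|_*\|B'\|_{op}$. Moreover $\|K_{u_i}\|_*\le C$ and $\|K_{u_i}\|_{op}=e^{-\pi^2u_i}\ge e^{-3\pi^2}$, so $\|\bar M_i\|_{op}\le(1+C\eta)e^{-\pi^2u_i}$. In the telescoping sum
\[
\bar M_{0,t}-K_u=\sum_{i=1}^rK_{u_1}\cdots K_{u_{i-1}}(\bar M_i-K_{u_i})\bar M_{i+1}\cdots\bar M_r,
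\]
each term thus has $\|\cdot\|_*$-norm at most $C\eta(1+C\eta)^r\lambda$. The total is at most $Cn^{-1/16}(\log n)^2\lambda$, which proves \eqref{regular}. \qed

\subsection{Proof of (\ref{low}) for CAT schedules}\label{subsecCAT}
Let $\PP(\zeta=y)=2^{-y-2}$ for integers $y\ge-1$, so that $\E\zeta=0$ and $\E\zeta^2=2$. In a left-to-right sweep, a card at $x$ moves to a site distributed as $((x\vee2)+\zeta)\wedge n$. Let $F$ be the matrix of this sweep and $\gamma=e^{-\pi^2j^2/n^2}$. Viewing $\varphi_j$ as a function on $\mathbb R$, Taylor's formula gives
\[
\E\varphi_j(x+\zeta)=\gamma\varphi_j(x)+O(j^3/n^3).
\]
The derivative of $\varphi_j$ vanishes at $\frac12$ and at $n+\frac12$. So the two boundary corrections change the left side by at most $Cj^2n^{-2}(\one_{\{x=1\}}+2^{-(n-x)})$. Hence
\[
\sum_x|F\varphi_j(x)-\gamma\varphi_j(x)|\le Cj^3/n^2 .
\]
By reflection, the same holds for a right-to-left sweep.

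Let $F_1,\dots,F_N$ be the matrices of the complete sweeps in segment $i$, so that $N=u_in^2+O(n)$. Then
\[
F_1\cdots F_N\varphi_j-\gamma^N\varphi_j=\sum_{s=1}^N\gamma^{N-s}F_1\cdots F_{s-1}(F_s-\gamma I)\varphi_j .
\]
By Lemma \ref{shape}(d), the entries of $F_1\cdots F_{s-1}$ are at most $1/n+Cs^{-1/2}$. These bounds add up to at most $Cn$, so the right side is at most $Cj^3/n$ in supremum norm. An incomplete final sweep moves a card by $O(1)$ on average, and adds an error $O(j/n)$. Finally, $|\gamma^N-e^{-\pi^2j^2u_i}|\le Cj^2/n$. Thus $\|\epsilon_{i,j}\|_\infty\le Cj^3/n$, which implies \eqref{low}. \qed

\subsection{Proof of (\ref{low}) for the AT schedule}\label{subsecAT}
Here expectations are over the schedule. Shift time so that segment $i$ is $(0,T]$, with $T=2u_in^3$. We have $\E A_{e_s}\varphi_j=\gamma\varphi_j$, where $\gamma=1-\frac{1-\cos(\pi j/n)}{n-1}$. For $j\le n^{1/8}$ it follows that $|\gamma^T-e^{-\pi^2j^2u_i}|\le Cn^{-1/2}$. In the identity
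\[
M_{0,T}\varphi_j-\gamma^T\varphi_j=\sum_{s=1}^T\gamma^{T-s}M_{0,s-1}(A_{e_s}-\gamma I)\varphi_j
\]
the summands are martingale differences. By Lemma \ref{shape}(a), coordinate $b$ of the $s$-th summand has conditional variance at most
\[
\frac1{4(n-1)}\sum_{e=1}^{n-1}\big(M_{0,s-1}(b,e)-M_{0,s-1}(b,e+1)\big)^2\big(\varphi_j(e)-\varphi_j(e+1)\big)^2
\le\frac{Cj^2}{n^5}\,\Delta(M_{0,s-1})^2 .
\]
If $N$ complete rounds precede step $s$, then $\E\Delta(M_{0,s-1})^2\le Cn^2/(N+1)$, by Lemma \ref{shape}(d) and the trivial bound $\Delta\le n$. Summing over $s$, the variance of $M_{0,T}\varphi_j(b)$ is at most $Cj^2n^{-2}\log^3n$. By Chebyshev's inequality and a union bound over $b$, $i$ and $j\le n^{1/8}$, the estimate \eqref{low} fails with probability at most $Cn^{-3/8}\log^4n$. \qed

\begin{thebibliography}{99}
\bibitem{Bolthausen} E. Bolthausen. An estimate of the remainder in a combinatorial central limit theorem. \emph{Z. Wahrsch. Verw. Gebiete} 66:379--386, 1984.
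\bibitem{CLL} E. Carlen, E. H. Lieb and M. Loss. An inequality of Hadamard type for permanents. \emph{Methods Appl. Anal.} 13(1), 2006.
\bibitem{Chen} J. P. Chen. Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori. arXiv:2609.10304, 2026.
\bibitem{Defant} C. Defant. Cutoff for the adjacent transposition shuffle on a cycle. arXiv:2609.40076, 2026.
\bibitem{EKY} L. Erd\H{o}s, A. Knowles and H.-T. Yau. Averaging fluctuations in resolvents of random band matrices. \emph{Ann. Henri Poincar\'e} 14:1837--1926, 2013.
\bibitem{Jiang} Y. Jiang. Cutoff and a Gaussian-shift profile for the Rudvalis shuffle. arXiv:2611.01597, 2026.
\bibitem{KM} S. Karlin and J. McGregor. Coincidence probabilities. \emph{Pacific J. Math.} 9:1141--1164, 1959.
\bibitem{Lacoin} H. Lacoin. Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. \emph{Ann. Probab.} 44(2):1426--1487, 2016.
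\bibitem{LacoinProfile} H. Lacoin. The cutoff profile for the simple exclusion process on the circle. \emph{Ann. Probab.} 44(5):3399--3430, 2016.
\bibitem{Morris06} B. Morris. The mixing time for simple exclusion. \emph{Ann. Appl. Probab.} 16(2):615--635, 2006.
\bibitem{Morris09} B. Morris. Improved mixing time bounds for the Thorp shuffle and $L$-reversal chain. \emph{Ann. Probab.} 37(2):453--477, 2009.
\bibitem{NN} D. Nam and E. Nestoridi. Cutoff for the cyclic adjacent transposition shuffle. \emph{Ann. Appl. Probab.} 29(6):3861--3892, 2019. arXiv:1805.10508.
\bibitem{TY} P. Tang and S. Yang. Cutoff of the interchange process with inhomogeneous conductances. arXiv:2611.36779, 2026.
\bibitem{Wilson} D. B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14(1):274--325, 2004.
\end{thebibliography}

\end{document}
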